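\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\mcL}{\mathcal L}
\newcommand{\mcE}{\mathcal E}
\newcommand{\mcN}{\mathcal N}
\newcommand{\mcZ}{\mathcal Z}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Long-range Bernoulli model at all energies]{Localization on the whole spectrum for the one-dimensional Anderson--Bernoulli model with long-range hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be any non-scalar self-adjoint convolution on $\Z$ with exponentially decaying kernel, and let $V$ be any bounded non-constant i.i.d.\ potential, for instance a Bernoulli one. We prove that $T+\lambda V$ exhibits Anderson localization on its whole spectrum for all small $\lambda\neq0$, and for all $\lambda\ne0$ outside a set of logarithmic capacity zero. For every $\lambda\neq0$, any continuous spectrum is carried by a deterministic set of capacity zero. The proof uses no transfer matrices and no deterministic quantitative unique continuation. Its only quantitative input is the finiteness of the logarithmic potential of the density of states.
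\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

In one dimension, any amount of i.i.d.\ disorder is expected to localize all states. For the Laplacian this is the theorem of Carmona, Klein and Martinelli \cite{CKM87}, which includes Bernoulli potentials. It has been extended to strips and other finite-range models \cite{KLS90,MS22}. These proofs rest on products of random matrices, which give both a positive Lyapunov exponent and a substitute for the Wegner estimate.

A general hopping of infinite range has no transfer matrices. If the potential has a density, spectral averaging is still available; see \cite{AM93,JM99}, and the recent result of Jiang and Shi \cite{JS26} for power-law hopping at every disorder. For Bernoulli potentials, localization was observed numerically by Yeung and Oono \cite{YO87}. The rigorous approach goes back to the multi-scale analysis of Bourgain \cite{Bou04} and Bourgain--Kenig \cite{BK05}. Combined with unique continuation principles, it gives localization near the spectral edge for the Laplacian on $\Z^2$ \cite{DS20}, on $\Z^3$ \cite{LZ22}, and on every $\Z^d$ \cite{LLZ26}.

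The works closest to ours are two papers of Liu, Shi and Zhang. In \cite{LSZ25} they proved localization near the edge on $\Z^d$ for exponentially decaying hopping and an alloy-type Bernoulli potential, whose tails make unique continuation unnecessary. In \cite{LSZ26} they proved localization near the edge on $\Z$ for the pure Bernoulli potential, when the symbol of the hopping is rational. They also showed that quantitative unique continuation fails for some exponentially decaying hoppings, and left the general exponentially decaying case open, even near the edge.

We treat the pure Bernoulli potential on $\Z$ for {\it every} exponentially decaying hopping and on the {\it whole} spectrum, for all couplings outside a set of capacity zero.

\subsection{Main results}
Consider on $\ell^2(\Z)$ the operator
\[
H=H_\lambda(\omega)=T+\lambda V(\omega),\qquad T(x,y)=t(x-y),\qquad \lambda\in\R,
\]
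under the following assumptions.
\begin{itemize}
\item[\textbf{(A1)}] $t(-n)=\overline{t(n)}$, and $t(n)\neq0$ for some $n\neq0$.
\item[\textbf{(A2)}] $|t(n)|\le Ce^{-c_0|n|}$ for some $c_0>0$.
\item[\textbf{(A3)}] The $V_x$ are real, i.i.d., bounded and not almost surely constant.
\end{itemize}
The symbol of $T$ is $F(w)=\sum_nt(n)w^n$. We say that $H$ exhibits {\it Anderson localization} on a Borel set $A$ if the spectral subspace of $A$ is spanned by eigenfunctions, and every eigenfunction with eigenvalue in $A$ decays exponentially.

\begin{thm}\label{Main}
Assume \textbf{(A1)--(A3)}. There is a set $\mathcal P\subset\R$ of logarithmic capacity zero, hence of Hausdorff dimension zero, such that for every $\lambda\notin\mathcal P\cup\{0\}$, almost surely $H_\lambda$ exhibits Anderson localization on $\R$. Moreover:
\begin{enumerate}
\item $\mathcal P$ does not meet some interval $(-\lambda_0,\lambda_0)$ with $\lambda_0>0$;
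\item $\mathcal P$ is empty if $|t(n)|\le C|n|^{-b|n|}$ for some $b>2$ and all $n\ne0$.
\end{enumerate}
\end{thm}

This follows from a statement that holds for every coupling. Let $\mu_\omega$ be the spectral measure of $\delta_0$, let $N=N_\lambda=\E\mu_\omega$ be the density of states measure, and put
\[
\mcL(E)=\mcL_\lambda(E)=\int\log|E-E'|\,dN_\lambda(E')\in[-\infty,\infty).
\]

\begin{thm}\label{Criterion}
Assume \textbf{(A1)--(A3)} and $\lambda\neq0$. Almost surely, $H_\lambda$ exhibits Anderson localization on $\{E:\mcL_\lambda(E)>-\infty\}$. In particular, its continuous spectrum is carried by a deterministic set of capacity zero, and it has no absolutely continuous spectrum.
\end{thm}

\begin{cor}\label{Rational}
Suppose in addition that $F$ is rational and that $V_0$ takes two values. For every $\lambda\ne0$, almost surely $H_\lambda$ has pure point spectrum, and it exhibits Anderson localization off a deterministic set of at most two energies.
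\end{cor}

The corollary includes the kernels $t(n)=e^{-c|n|}$ considered in \cite{YO87}.

\begin{rmk}
We do not know whether the spectrum is always pure point for $\lambda\in\mathcal P$. Our decay rates depend on the energy, and we do not claim dynamical localization. The hoppings of sub-exponential and power-law decay, also raised in \cite{YO87,LSZ26}, are not covered.
\end{rmk}

Theorem \ref{Criterion} is deduced from an estimate at fixed energy. Given $\gamma>0$, call an interval $\Lambda=[a,a+8L)$ {\it $(E,r)$-good} if the following holds. Whenever $z\in\C$, $|z-E|\le r$, and
\[
(H-z)u=0\ \text{on }\Lambda,\qquad |u(x)|\le1+\dist(x,\Lambda)\ \text{on }\Z,
\]
we have $|u(x)|<e^{-\gamma L}$ for $a+L\le x\le a+7L$. This depends only on $V|_\Lambda$. By compactness, its failure is a closed condition on $(V|_\Lambda,E)$. Put
\[
L_k=2^k,\qquad r_k=e^{-\gamma L_k/100},\qquad p_k(E)=\P\big([0,8L_k)\text{ is not }(E,7r_k)\text{-good}\big).
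\]

\begin{thm}\label{Fixed}
Under the assumptions of Theorem \ref{Criterion}, there is a countable set $\mathcal X$ with the following property. If $E\in\R\setminus\mathcal X$ and $\mcL(E)>-\infty$, then $\sum_kp_k(E)<\infty$ for all sufficiently small $\gamma>0$.
\end{thm}

\subsection{New ingredients of the proof}
\begin{itemize}
\item {\it The initial scale.} Lifshitz tails are of no use inside the spectrum. We use rare stretches of potential on which $E$ lies in a gap. Such barriers appear in proofs of the absence of absolutely continuous spectrum \cite{KKS85,SS89}. At a fixed energy, a resonance with the surroundings can cancel the effect of a barrier, and here the coupling to the surroundings may have infinite rank. Our key lemma (Lemma \ref{Key}) constructs a random barrier that is unlikely to resonate with any given regular environment.

\item {\it Unique continuation.} We need only a weak almost sure version. It follows from $\mcL(E)>-\infty$ through a Szeg\H{o}-type formula for Gram determinants (Lemma \ref{UC}).

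\item {\it The large scales.} The barriers are chained together by a deletion procedure, a variant of Gou\"ezel's pivotal times \cite{Gou22}.

\item {\it The energy and the coupling.} Our probability bounds are only summable over dyadic scales. The usual union bound over finite-volume eigenvalues \cite{vDK89} is therefore too expensive, and we weight energies by the spectral measure instead. Finally, the logarithmic energy $\int\mcL_\lambda\,dN_\lambda$ extends to a subharmonic function of $\lambda$ that is finite at $\lambda=0$. This use of subharmonicity is in the spirit of Herman \cite{Her83} and Craig--Simon \cite{CS83}.
\end{itemize}

\subsection{Structure of the paper and the notation}
In \S\ref{initial} we construct the random barriers, and in \S\ref{large} we prove Theorem \ref{Fixed}. Theorem \ref{Criterion} is proved in \S\ref{energy}. Theorem \ref{Main} and Corollary \ref{Rational} are proved in \S\ref{coupling}. Appendix \ref{Floquet} contains an argument from Floquet--Bloch theory. In \S\S\ref{initial}--\ref{energy} we absorb $\lambda$ into $V$.

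Intervals of sites are subsets of $\Z$, and $1_I$ is multiplication by the indicator of $I$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $\ell^2(\Z)$. Constants $C$ may change from line to line. Put $J_y=1_{[y,\infty)}T-T1_{[y,\infty)}$. Its kernel vanishes unless the two arguments lie on different sides of $y-\frac12$, so
\begin{equation}\label{J}
|J_y(x,x')|\le Ce^{-c_0(|x-y|+|x'-y|)}.
\end{equation}
Let $I=[a,b)$, let $U$ be a real potential, and let $z\in\C$, $E\in\R$. For $u,u'=O(e^{c_0|x|/2})$ we have
\begin{gather}
(T+U-z)(1_Iu)=1_I(T+U-z)u-J_au+J_bu,\label{cut}\\
\langle u,1_I(T+U-E)u'\rangle-\langle (T+U-E)u,1_Iu'\rangle=\langle u,J_au'\rangle-\langle u,J_bu'\rangle.\label{Green}
\end{gather}

\section{Estimates at the initial scale}\label{initial}

\subsection{Barriers}
Fix two points $v_0\ne v_1$ in the support of the law of $V_0$. The first lemma is proved in Appendix \ref{Floquet}.

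\begin{lem}\label{Gap}
For every real $E$ outside a countable set, there is a periodic $W:\Z\to\{v_0,v_1\}$ with $E\notin\sigma(T+W)$.
\end{lem}

\begin{lem}\label{OneSided}
There is $c_+\in\C$ with the following property. If $u=O(e^{c_0|x|/2})$, $u(R)\neq0$, and $u=Tu=0$ on $(R,\infty)$, then $(Tu)(R)=c_+u(R)$.
\end{lem}
\begin{proof}
Take two such functions $u,u'$, translated so that $R=0$ for both. The sum $\sum_{x,y\le0}t(-x-y)u(x)u'(y)$ converges absolutely. Summing first over $x$ gives $(Tu)(0)u'(0)$. Summing first over $y$ gives $u(0)(Tu')(0)$.
\end{proof}

Let $c_-$ be the corresponding constant for left half-lines. For a periodic $W:\Z\to\{v_0,v_1\}$ and $E\notin\sigma(T+W)$, put
\[
G=(T+W-E)^{-1},\qquad d_x=v_0+v_1-2W_x,\qquad \tau_x=d_x^{-1}+G(x,x).
\]
Thus adding $d_x$ to $W_x$ exchanges $v_0$ and $v_1$. Since $\tau_x$ is strictly increasing in $E$ on each gap, it has countably many zeros. Let $\mathcal X$ consist of these zeros for all $W$ and $x$, the exceptional energies of Lemma \ref{Gap}, and the real numbers among $c_\pm+v_0$ and $c_\pm+v_1$. This set is countable.

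Until the end of \S\ref{large}, fix $E\notin\mathcal X$ and a potential $W$ given by Lemma \ref{Gap}. Put $\tau_*=\min_x|\tau_x|>0$. By the Combes--Thomas estimate, which applies under \textbf{(A2)}, the kernel of $G$ decays exponentially. Choose a multiple $s$ of the period of $W$ such that
\[
\sup_x\sum_{y:\,|y-x|\ge s}|G(x,y)|\le\tau_*/10 .
\]
Call $S\subset\Z$ {\it sparse} if its points are at mutual distance at least $s$, and put $W_S=W+d1_S$. The operator $M_S=1_S(d^{-1}+G)1_S$ on $\ell^2(S)$ differs from ${\rm diag}(\tau_x)$ by at most $\tau_*/10$ in norm. Hence
\[
G_S:=(T+W_S-E)^{-1}=G-G1_SM_S^{-1}1_SG
\]
exists and is bounded uniformly in $S$.

Suppose that $S\cup S'$ is a sparse disjoint union, and that $S'$ lies in one residue class modulo $s$. Then $\tau_x$ is constant on $S'$, and $1_{S'}(d^{-1}+G_S)1_{S'}$ is a Schur complement of $M_{S\cup S'}$. It differs from that constant by at most $\tau_*/2$, so
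\begin{equation}\label{definite}
|\langle f,(d^{-1}+G_S)f\rangle|\ge\tfrac12\tau_*\|f\|^2,\qquad f\in\ell^2(S').
\end{equation}

Fix a small $\delta_0>0$. A {\it barrier} is a real potential $B$ with $\|B-W_S\|_\infty\le\delta_0$ for some sparse $S$. The resolvents of all barriers at $E$ are uniformly bounded. By Combes--Thomas we can therefore fix $\kappa\in(0,c_0/4]$ such that
\[
|(T+B-E)^{-1}(x,y)|\le Ce^{-4\kappa|x-y|}
\]
for all barriers. Define
\[
\|u\|_y=\Big(\sum_xe^{-2\kappa|x-y|}|u(x)|^2\Big)^{1/2},\qquad X=\{u:\|u\|_0<\infty\}.
\]
The space $X$ is a Hilbert space, and $\|u\|_y\le e^{\kappa|y-y'|}\|u\|_{y'}$. By \eqref{J},
\begin{equation}\label{Jbounds}
\begin{gathered}
\|J_yu\|\le C\|u\|_y,\qquad |\langle u,J_yu'\rangle|\le C\|u\|_y\|u'\|_y,\\
|((T+B-E)^{-1}J_yu)(x)|\le Ce^{-3\kappa|x-y|}\|u\|_y .
\end{gathered}
\end{equation}
If $u\in X$ solves $(T+B-E)u=0$ on $[a,b)$, then \eqref{cut} gives
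\begin{equation}\label{barrier}
|u(x)|\le C\big(e^{-3\kappa(x-a)}\|u\|_a+e^{-3\kappa(b-x)}\|u\|_b\big),\qquad a\le x<b.
\end{equation}
Finally, suppose that $u\in X$ and that $f=1_{[0,\infty)}(T+W_S-E)u$ is finitely supported. Letting $b\to\infty$ in \eqref{cut} gives
\begin{equation}\label{half}
1_{[0,\infty)}u=G_S(f-J_0u).
\end{equation}

\subsection{A key non-resonance lemma}
Call a real potential $U$ on $(-\infty,0)$ {\it $K$-regular} if
\[
\|e^{\kappa x/2}v\|\le K\|(T+U-E)v\|
\]
for all finitely supported $v$ with support in $(-\infty,0)$. The norm on the right is taken over all of $\Z$. If $U$ is $K$-regular and $u\in X$ solves $(T+U-E)u=0$ on $[a,0)$, then by \eqref{cut}
\begin{equation}\label{regular}
\|e^{\kappa x/2}1_{[a,0)}u\|\le K\|J_0u\|+CK\|u\|_a.
\end{equation}

\begin{lem}\label{Key}
Let $K\ge1$ and $\varepsilon>0$. For every large integer $k$ there is a random sparse set $S\subset[0,k)$ with the following property. For each $K$-regular $U$ and each $a\le0$, the following holds with probability at least $1-\varepsilon$. Let $m\ge k$, and let $B$ be a barrier with $|B-W_S|\le\delta_0/k$ on $[0,k)$. If $u\in X$ solves $(T+U-E)u=0$ on $[a,0)$ and $(T+B-E)u=0$ on $[0,m)$, then
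\begin{equation}\label{nonres}
\|u\|_0\le k\,(\|u\|_a+\|u\|_m).
\end{equation}
\end{lem}

\begin{proof}
{\it Step 1: the random set.} Let $\mathcal C$ be the set of $u\in X$ with $\|u\|_0=1$ that satisfy
\begin{equation}\label{tempered}
\|e^{\kappa x/2}1_{(-\infty,0)}u\|\le K\|J_0u\|
\end{equation}
and solve $(T+W_S-E)u=0$ on $[0,\infty)$ for some sparse $S$. The left tails of such functions are uniformly small in $X$ by \eqref{tempered}, and the right tails by \eqref{half}. The sparse sets form a compact space in the product topology. Hence $\mathcal C$ is compact in $X$.

No $u\in\mathcal C$ vanishes on a right half-line. Indeed, if its last nonzero value were at $R\ge0$, Lemma \ref{OneSided} would give $E=c_++W_S(R)\in\mathcal X$. If $u=0$ on $[0,\infty)$, the equation gives $J_0u=0$, and then $u=0$ by \eqref{tempered}.

By compactness, for each $n$ there is $n'$ such that no $u\in\mathcal C$ vanishes identically on $[n,n')$. Choose successive intervals $I_i=[n_i,n_i')$ of this kind, with $n_1=0$ and $n_{i+1}=n_i'+s$. Let $\nu$ be the uniform product measure on $\{0,1,\dots,s\}^{\mathbb N}$, and put
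\[
S(\beta)=\bigcup_{i:\ \beta_i\neq0}\{x\in I_i:\ x\equiv\beta_i \bmod s\}.
\]
This set is sparse. We take $S=S(\beta)\cap[0,k)$.

{\it Step 2: a limiting environment.} Suppose that the lemma fails for infinitely many $k$, with data $U_k$ and $a_k$. The set $\mcZ_k$ of $\beta$ for which the conclusion fails depends on finitely many coordinates, and $\nu(\mcZ_k)>\varepsilon$. Along a subsequence, $\mcZ_k$ converges in the Hausdorff metric to a compact set $\mcZ$, and $\nu(\mcZ)\ge\varepsilon$. The failure of \eqref{nonres} forces $e^{\kappa|a_k|}>k$, so $a_k\to-\infty$.

Fix a free ultrafilter on this subsequence. In the rest of this step, limits in $k$ are taken along it. Let $\mcE\subset X$ be the closure of the set of norm limits of sequences $u_k\in X$ such that
\[
(T+U_k-E)u_k=0\ \text{on }[a_k,0),\qquad \|u_k\|_{a_k}\to0.
\]
It is a closed linear subspace. By \eqref{regular}, its elements satisfy \eqref{tempered}. By \eqref{Green} on $[a_k,0)$ and \eqref{Jbounds},
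\begin{equation}\label{isotropic}
\langle u,J_0u'\rangle=0\qquad\text{for all }u,u'\in\mcE.
\end{equation}
Put
\[
\mcN(\beta)=\{u\in\mcE:\ (T+W_{S(\beta)}-E)u=0\text{ on }[0,\infty)\},\qquad n(\beta)=\dim\mcN(\beta).
\]
The unit sphere of $\mcN(\beta)$ lies in $\mathcal C$. So $n$ is finite and upper semicontinuous, hence bounded and Borel.

We claim that $n\ge1$ on $\mcZ$. Given $\beta\in\mcZ$, choose $\beta^{(k)}\in\mcZ_k$ converging to $\beta$. Choose corresponding $m_k$ and $u_k$ with $\|u_k\|_0=1$ and $\|u_k\|_{a_k}+\|u_k\|_{m_k}<1/k$. By \eqref{barrier} and \eqref{regular},
\[
\|1_{\{|x|>R\}}u_k\|_0\le CKe^{-\kappa R/2}+2/k .
\]
So $u_k$ converges in $X$. Its limit is a unit vector in $\mcN(\beta)$.

{\it Step 3: changing one coordinate.} Fix $\beta$ and write $G_\beta=G_{S(\beta)}$. There is $C_\beta$ such that
\begin{equation}\label{Fredholm}
\|v\|_0\le C_\beta\|f\|,\qquad f:=1_{[0,\infty)}(T+W_{S(\beta)}-E)v,
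\end{equation}
whenever $v\in\mcE$ is orthogonal in $X$ to $\mcN(\beta)$ and $f$ is finitely supported. Otherwise there would be such unit vectors with $\|f\|\to0$. By \eqref{tempered} and \eqref{half}, a subsequence would converge to a unit vector of $\mcN(\beta)$ orthogonal to $\mcN(\beta)$.

Suppose that $\beta_i=0$ and that $\beta'$ differs from $\beta$ only in coordinate $i$. Put $S'=S(\beta')\setminus S(\beta)\subset I_i$. Decompose $u'\in\mcN(\beta')$ as $u'=u+v$, with $u\in\mcN(\beta)$ and $v$ orthogonal to $\mcN(\beta)$. The function $f$ in \eqref{Fredholm} is then $f=-d1_{S'}u'$.

Apply \eqref{Green} to $u,u'$ on $[0,b)$ and let $b\to\infty$. The term at $0$ vanishes by \eqref{isotropic}. The term at $b$ tends to zero, since $u$ and $u'$ decay exponentially on the right by \eqref{half}. Thus $\langle u,f\rangle=0$. Using \eqref{half} for $v$, we obtain
\[
-\langle f,d^{-1}f\rangle=\langle f,u'\rangle=\langle f,v\rangle=\langle f,G_\beta f\rangle-\langle f,G_\beta J_0v\rangle .
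\]
Now \eqref{definite}, \eqref{Jbounds} and \eqref{Fredholm} give
\[
\tfrac12\tau_*\|f\|^2\le|\langle f,G_\beta J_0v\rangle|\le CC_\beta e^{-3\kappa n_i}\|f\|^2 .
\]
If $i$ is large in terms of $\beta$, then $f=0$. So every element of $\mcN(\beta')$ lies in $\mcN(\beta)$ and vanishes on $S'$.

If $n(\beta)\ge1$, some element of $\mcN(\beta)$ is nonzero at a point $x\in I_i$, by Step 1. Choosing $\beta'_i\in\{1,\dots,s\}$ congruent to $x$ gives $n(\beta')<n(\beta)$.

{\it Step 4: conclusion.} Let $\mathcal A_i$ be the set of $\beta$ at which no change of coordinate $i$ changes $n$. Approximate $n$ and $1_\mcZ$ in measure by functions of finitely many coordinates. This shows that, as $i\to\infty$,
\[
\nu(\mathcal A_i)\to1,\qquad \nu(\mcZ\cap\{\beta_i=0\})\to\frac{\nu(\mcZ)}{s+1}>0 .
\]
Hence some $\beta$ belongs to $\mcZ\cap\{\beta_i=0\}\cap\mathcal A_i$ for infinitely many $i$. This contradicts Steps 2 and 3.
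\end{proof}

Reflecting $\Z$ gives a mirror version of $K$-regularity and of Lemma \ref{Key}, for an environment on the right of the barrier.

\section{Estimates at the large scales}\label{large}
In this section we assume in addition that $\mcL(E)>-\infty$.

\subsection{A weak form of unique continuation}
\begin{lem}\label{UC}
Let $\sigma_n$ be the largest constant such that
\[
\|(H-E)v\|\ge\sigma_n\|1_{[-n,0)}v\|
\]
for all finitely supported $v$ with support in $(-\infty,0)$. Almost surely, $\sigma_n>0$ for all $n$ and $\sigma_n\ge e^{-o(n)}$. The mirror statement holds on $[0,\infty)$.
\end{lem}
\begin{proof}
Let $\psi_y=(H-E)\delta_y$, and let $\Gamma_I=1_I(H-E)^21_I$ be the Gram matrix of $(\psi_y)_{y\in I}$. Let $h_y$ be the distance from $\psi_y$ to the span of $\{\psi_{y'}:y'<y\}$. The sequence $(h_y)$ is bounded, stationary and ergodic. By Gram--Schmidt and monotone convergence,
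\[
\ell_*:=\E\log h_0=\lim_{r\to\infty}\frac1{2r}\E\log\det\Gamma_{[0,r)}.
\]
Jensen's inequality, applied in an eigenbasis of $\Gamma_I$, gives
\[
\log\det(\Gamma_I+\delta)\ge\sum_{y\in I}\langle\delta_y,\log((H-E)^2+\delta)\delta_y\rangle .
\]
Take expectations and let $\delta\downarrow0$. This yields $\ell_*\ge\mcL(E)>-\infty$.

Project the vectors $\psi_y$, $-n\le y<0$, onto the orthogonal complement of $\{\psi_y:y<-n\}$. Let $\widetilde\Gamma_n$ be the Gram matrix of the projections. Then $\widetilde\Gamma_n\le\Gamma_{[-n,0)}$, and the least eigenvalue of $\widetilde\Gamma_n$ is $\sigma_n^2$. By Birkhoff's theorem,
\[
\det\widetilde\Gamma_n=\prod_{y=-n}^{-1}h_y^2=e^{2n\ell_*+o(n)}>0 .
\]
Given $\epsilon>0$, choose $r$ and $\delta>0$ with $\E\log\det(\Gamma_{[0,r)}+\delta)\le2r(\ell_*+\epsilon)$. If $r$ divides $n$, Fischer's inequality and the law of large numbers give
\[
\det\widetilde\Gamma_n\le\frac{\sigma_n^2}{\delta}\det(\widetilde\Gamma_n+\delta)\le\frac{\sigma_n^2}{\delta}\prod_{j=1}^{n/r}\det(\Gamma_{[-jr,-jr+r)}+\delta)\le\sigma_n^2e^{2n(\ell_*+\epsilon)+o(n)}.
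\]
Since $\sigma_n$ is non-increasing, $\liminf n^{-1}\log\sigma_n\ge-\epsilon$.
\end{proof}

The lemma has two consequences. First, almost surely
\begin{equation}\label{nodefect}
\|v\|\le e^{o(L)}\|(H-E)v\|\qquad\text{for all $v$ supported in }[0,16L).
\end{equation}
Second, $\sum_ne^{-\kappa n}\sigma_n^{-2}<\infty$ almost surely. We can therefore fix $K$ such that $V|_{(-\infty,0)}$ is $K$-regular with probability at least $1-\frac1{400}$, and likewise on the right.

\subsection{Gates}
Apply Lemma \ref{Key} and its mirror version with this $K$, with $\varepsilon=16^{-100}$, and with a common $k$. Let $m\ge k+s$ be a large multiple of $s$. Let $S^-\subset[0,k)$ and $S^+\subset[2m-k,2m)$ be independent copies of the two random sets, the second translated by $2m$. Given these sets, sample $V_x$, $0\le x<2m$, independently from the law of $V_0$ conditioned on
\[
|V_0-W_{S^-\cup S^+}(x)|\le\delta_0/k .
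\]
Call the resulting law $\rho$. Under $\rho$, the potential is the restriction of a barrier, and its two halves are independent.

Since $v_0$ and $v_1$ lie in the support of the law of $V_0$, the true law of $V|_{[0,2m)}$ has the form $\vartheta\rho+(1-\vartheta)\rho'$. Here $\vartheta\in(0,1)$ and $\rho'$ is a probability measure. We may therefore generate $V$ as follows. Mark each block $[2mj,2m(j+1))$ independently with probability $\vartheta$. Then sample the marked blocks from $\rho$ and the others from $\rho'$.

A marked block is called a {\it gate}. It is {\it regular} if the potentials to its left and to its right are $K$-regular, after translation. This property does not involve the block itself. So the density of irregular gates among all blocks is at most $\vartheta/200$.

Consider a gate $[x,x+2m)$ with center $y=x+m$. For $a\le x$, let $\mathcal F^-(a,y)$ be the following event: the potential to the left of $x$ is $K$-regular, and some $u\in X$ solving $(H-E)u=0$ on $[a,y)$ satisfies
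\[
\|u\|_x>k(\|u\|_a+\|u\|_y).
\]
This event is determined by $V|_{(-\infty,y)}$. By Lemma \ref{Key}, its conditional probability given the marks and $V|_{(-\infty,x)}$ is at most $\varepsilon$. Now take distinct gates with centers $y_1,\dots,y_r$, and points $a_j\le y_j-m$, all determined by the marks. Conditioning from left to right gives
\begin{equation}\label{product}
\P\Big(\bigcap_{j=1}^r\mathcal F^-(a_j,y_j)\ \Big|\ \text{marks}\Big)\le\varepsilon^r.
\end{equation}
Define $\mathcal F^+(y,b)$ for $b\ge x+2m$ symmetrically. It obeys the same bound.

Suppose that the gate is regular and that neither $\mathcal F^-(a,y)$ nor $\mathcal F^+(y,b)$ occurs. If $u\in X$ solves $(H-E)u=0$ on $[a,b)$, then \eqref{barrier} gives
\[
\|u\|_y\le Ce^{-\kappa m}(\|u\|_x+\|u\|_{x+2m})\le Cke^{-\kappa m}(\|u\|_a+\|u\|_b+2\|u\|_y).
\]
We fix $m$ so large that $Cke^{-\kappa m}\le\frac16$. Then
\begin{equation}\label{three}
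\|u\|_y\le\tfrac14(\|u\|_a+\|u\|_b).
\end{equation}

\subsection{A coupling lemma}
\begin{lem}\label{Chain}
Put $\gamma_0=\vartheta/(20m)$ and fix $\alpha\in(0,\frac12]$. Almost surely the following holds for all large $L$, with $\ell=\lfloor\alpha L\rfloor$. If $u\in X$ solves $(H-E)u=0$ on $I=[y-\ell,y+\ell)\subset[0,16L)$, then
\[
\|u\|_y\le e^{-2\gamma_0\ell}\max(\|u\|_{y-\ell},\|u\|_{y+\ell}).
\]
\end{lem}
\begin{proof}
Let $y_1<\dots<y_n$ be the centers of the gates contained in $I$, and put $y_0=y-\ell$, $y_{n+1}=y+\ell$. By Birkhoff's theorem, the following hold uniformly in $I$ for large $L$:
\begin{itemize}
\item $n=(1+o(1))\vartheta\ell/m$;
\item each quarter of $I$ contains $(\frac14+o(1))n$ of the centers;
\item at most $n/100$ of the gates are irregular.
\end{itemize}

Delete the irregular gates from the list $y_0,\dots,y_{n+1}$. Then repeat the following operation as long as possible. Pick a remaining $y_j$ with $1\le j\le n$, with current neighbors $y_i<y_j<y_{i'}$, such that $\mathcal F^-(y_i,y_j)$ or $\mathcal F^+(y_j,y_{i'})$ occurs, and delete it.

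For a deletion caused by $\mathcal F^-$, record the arc $(i,j)$. These arcs have distinct right endpoints. They also do not cross. Indeed, suppose that $(i_1,j_1)$ and $(i_2,j_2)$ are arcs with $i_1<i_2<j_1<j_2$. Then $i_2$ was deleted before $j_1$, and $j_1$ before $j_2$. But $i_2$ was still present when $j_2$ was deleted, a contradiction.

Such a system of arcs is determined by the set of its right endpoints and the multiplicities of its left endpoints. To recover it, scan from left to right and join each right endpoint to the nearest available left endpoint. So there are at most $2^n\binom{2n}{n}\le8^n$ systems. By \eqref{product}, given the marks, the probability of at least $n/100$ deletions of this type is at most $8^n\varepsilon^{n/100}=2^{-n}$. The same holds for $\mathcal F^+$. By the Borel--Cantelli lemma, for all large $L$ and all $I$, at most $3n/100$ gates are deleted. Each quarter of $I$ then retains at least $n/5$ centers.

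Every surviving center satisfies \eqref{three} with its two surviving neighbors. Put $M=\max(\|u\|_{y_0},\|u\|_{y_{n+1}})$. By the maximum principle and iteration, $\|u\|_{y_j}\le2^{-r}M$ at a surviving center that has at least $r$ surviving centers on each side. Choose surviving centers $y'$ and $y''$ in the second and third quarters of $I$. By \eqref{cut} and \eqref{nodefect},
\[
\|u\|_y\le\|1_{[y',y'')}u\|+\|u\|_{y'}+\|u\|_{y''}\le e^{o(L)}(\|u\|_{y'}+\|u\|_{y''})\le e^{o(L)}2^{-n/5}M.
\]
Since $\frac15\log2>\frac1{10}$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{Fixed}}
Let $0<\gamma<\gamma_0/2$, and choose $\alpha\le\frac12$ with $\gamma_0\alpha<\gamma/100$. Take $I=[y-\ell,y+\ell)$ as in Lemma \ref{Chain}. Suppose that $u\in X$ solves $(H-z)u=0$ on $I$, where $|z-E|\le7e^{-\gamma L/100}$. Put $M=\max(\|u\|_{y-\ell},\|u\|_{y+\ell})$. By \eqref{cut} and \eqref{nodefect},
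\[
\|1_Iu\|\le e^{o(L)}\big(M+|z-E|\,\|1_Iu\|\big),
\]
so $\|1_Iu\|\le e^{o(L)}M$.

By \eqref{nodefect} and duality, $1_I(H-E):\ell^2(\Z)\to\ell^2(I)$ has a right inverse of norm $e^{o(L)}$. So there is $v\in\ell^2(\Z)$ with $(H-E)(u-v)=0$ on $I$ and $\|v\|\le e^{o(L)-\gamma L/100}M$. Applying Lemma \ref{Chain} to $u-v$ gives, for large $L$,
\[
\|u\|_y\le e^{-\gamma_0\ell}\max(\|u\|_{y-\ell},\|u\|_{y+\ell}).
\]

Now let $u$ be as in the definition of goodness for $\Lambda=[8L,16L)$. Then $\|u\|_y\le C$ for $8L\le y\le16L$. Starting from $y\in[9L,15L]$, we can iterate the last inequality $\lfloor L/\ell\rfloor$ times. This gives
\[
|u(y)|\le Ce^{-\gamma_0L/2}<e^{-\gamma L}.
\]
Hence, almost surely, $[8L_j,16L_j)$ is $(E,7r_j)$-good for all large $j$. These intervals are disjoint, so the events are independent. The second Borel--Cantelli lemma gives $\sum_jp_j(E)<\infty$. \qed

\section{Proof of Theorem \ref{Criterion}: Elimination of the energy}\label{energy}
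Let $\mathbf P(d\omega,dE)=\P(d\omega)\mu_\omega(dE)$. Its second marginal is $N$. Fix $0<\gamma\le c_0$ and $M<\infty$, and put
\[
A=\Big\{E\in{\rm supp}\,N:\ \sum_kp_k(E)\le M\Big\}.
\]
The set $\{\mcL>-\infty\}$ contains no atom of $N$, so its intersection with $\mathcal X$ is $N$-null. By Theorem \ref{Fixed}, countably many sets of the form $A$ therefore cover $N$-almost all of $\{\mcL>-\infty\}$. It suffices to prove localization on $A$.

Write $\Delta_k(E)=[E-3r_k,E+3r_k]$. For large $k_0$, let $A'\subset A$ be the set of $E$ such that
\begin{equation}\label{density}
p_k(E)<1\quad\text{and}\quad N(\Delta_k(E))\le2N(\Delta_k(E)\cap A)\qquad\text{for all }k\ge k_0-3.
\end{equation}
By the differentiation theorem for the measure $N$, we have $N(A\setminus A')\to0$ as $k_0\to\infty$.

For an integer $D\ge1$, put
\[
Q_k=[-D-2L_k,D+2L_k),
\]
and let $\Lambda_k^\pm$ be the two intervals of length $8L_k$ adjacent to $Q_k$. Define two events.
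\begin{itemize}
\item $\mathcal H_k(E)$: on each side of the origin, $Q_k\setminus\{0\}$ contains an $(E,r_{k-3})$-good interval of length $8L_{k-3}$.
\item $\mathcal B_k(E)$: at least one of $\Lambda_k^\pm$ is not $(E,r_k)$-good.
\end{itemize}
Since $\Lambda^\pm_{k-3}\subset Q_k$, the complement of $\mathcal B_{k-3}(E)$ is contained in $\mathcal H_k(E)$.

\begin{lem}\label{Step}
For $k\ge k_0$, with $C$ independent of $k$, $k_0$ and $D$,
\[
\mathbf P\big(E\in A',\ \mathcal H_k(E)\cap\mathcal B_k(E)\big)\le C\int_Ap_k\,dN+Cr_k .
\]
\end{lem}
\begin{proof}
Put $\eta=r_k^2$, let $P_\eta$ be the Poisson kernel at height $\eta$, and write
\[
g_\omega(e)=(P_\eta*\mu_\omega)(e)=\pi^{-1}\operatorname{Im}(H(\omega)-e-i\eta)^{-1}(0,0).
\]
Define $\mathcal H'(e)$ like $\mathcal H_k$, but with $(e,\eta)$-good intervals. Define $\mathcal B'(e)$ like $\mathcal B_k$, but with $(e,2r_k)$-good intervals. If $|e-E|\le\eta$, then $\mathcal H_k(E)\subset\mathcal H'(e)$ and $\mathcal B_k(E)\subset\mathcal B'(e)$. Since $\int_{-\eta}^\eta P_\eta=\frac12$, the probability in the lemma is at most
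\begin{equation}\label{smooth}
2\int_{\dist(e,A')\le\eta}\E\big[g_\omega(e)1_{\mathcal H'(e)}1_{\mathcal B'(e)}\big]\,de .
\end{equation}

Obtain $\omega'$ from $\omega$ by resampling the potential outside $Q_k$. Assume $\mathcal H'(e)$, and put $u=(H(\omega)-e-i\eta)^{-1}\delta_0$. Then $\|u\|_\infty\le\eta^{-1}$. Let $a<0<b$ be the midpoints of the two good intervals. By goodness and \eqref{J},
\[
\|J_au\|+\|J_bu\|\le Ce^{-\gamma L_k/8}\eta^{-1}.
\]
By \eqref{cut}, $(H(\omega')-e-i\eta)1_{[a,b)}u=\delta_0-J_au+J_bu$. Therefore
\[
|g_\omega(e)-g_{\omega'}(e)|\le Ce^{-\gamma L_k/8}\eta^{-2}\le\eta .
\]
The configuration $\omega'$ is independent of $\mathcal B'(e)$. Hence \eqref{smooth} is at most
\[
C\eta+2\int dN(E')\int_{\dist(e,A')\le\eta}P_\eta(e-E')\,\P(\mathcal B'(e))\,de .
\]
The pairs with $|e-E'|>r_k$ contribute at most $C\eta/r_k=Cr_k$.

For the remaining pairs, take a maximal $r_k$-separated set $\{E_j\}\subset A'$, and put $\Delta^j=\Delta_k(E_j)$. Each $e$ is within $2r_k$ of some $E_j$, and then $E'\in\Delta^j$. For every $E''\in\Delta^j$, the disc of radius $2r_k$ about $e$ lies in the disc of radius $7r_k$ about $E''$. Thus $\P(\mathcal B'(e))\le2\inf_{\Delta^j}p_k$. By \eqref{density} and the bounded overlap of the $\Delta^j$, these pairs contribute at most
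\[
4\sum_jN(\Delta^j)\inf_{\Delta^j}p_k\le8\sum_j\int_{\Delta^j\cap A}p_k\,dN\le C\int_Ap_k\,dN .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Criterion}]
Let $k_0\le k<k_0+3$. Cover $A'$ by finitely many intervals of radius $r_{k-3}$ with centers $E_j\in A'$. Since $p_{k-3}(E_j)<1$, almost surely each half-line contains an $(E_j,7r_{k-3})$-good interval of length $8L_{k-3}$. So, with probability tending to one as $D\to\infty$, the event $\mathcal H_k(E)$ holds for all $E\in A'$ and these three values of $k$.

Consider the first $k\ge k_0$ at which $\mathcal B_k(E)$ occurs. If $k\ge k_0+3$, then $\mathcal H_k(E)$ holds automatically. Lemma \ref{Step} therefore gives
\begin{equation}\label{total}
\limsup_{D\to\infty}\mathbf P\Big(E\in A',\ \bigcup_{k\ge k_0}\mathcal B_k(E)\Big)\le C\sum_{k\ge k_0}\Big(\int_Ap_k\,dN+r_k\Big).
\end{equation}
The right side tends to zero as $k_0\to\infty$.

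Suppose that no $\mathcal B_k(E)$ with $k\ge k_0$ occurs. Let $u$ solve $(H-E)u=0$ on $\Z$, with $u=O(1+|x|)$. Then
\[
|u(x)|\le C_u(D+L_k)e^{-\gamma L_k}\qquad\text{for }D+3L_k\le|x|\le D+9L_k .
\]
These ranges cover all large $|x|$, so $u$ decays exponentially. By \eqref{total}, we conclude that for $\mathbf P$-almost every $(\omega,E)$ with $E\in A$, every linearly bounded solution decays exponentially.

Such a solution exists for $\mu_\omega$-almost every $E$, by Shnol's argument. Indeed, let $u_E(x)$ be the density of the measure $\langle\delta_x,1_{dE}(H)\delta_0\rangle$ with respect to $\mu_\omega$. Then $u_E(0)=1$ and $\int|u_E(x)|^2d\mu_\omega\le1$. It follows that, for almost every $E$, the function $u_E$ is linearly bounded and solves the equation.

Thus, almost surely, $\mu_\omega|_A$ is carried by eigenvalues all of whose eigenfunctions decay exponentially. By stationarity, the same holds for the spectral measure of every $\delta_x$. Each eigenvalue is an atom of one of these measures, so we have localization on $A$.

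Finally, $\mcL$ is subharmonic on $\C$ and not identically $-\infty$. Hence $\{\mcL=-\infty\}$ has capacity zero \cite{Ran95}.
\end{proof}

\section{Proof of Theorem \ref{Main}: The coupling constant}\label{coupling}
Let $\mathsf A(\zeta)$ be a stationary random operator on $\ell^2(\Z)$ or $\ell^2(\Z^2)$, depending on $\zeta$ in a domain of $\C$. Assume that its entries are holomorphic in $\zeta$ and obey a deterministic bound $Ce^{-c|x-y|}$, locally uniformly in $\zeta$. Put
\[
\mathcal D(\zeta)=\lim_{\delta\downarrow0}\tfrac12\,\E\big\langle\delta_0,\log(\mathsf A(\zeta)^*\mathsf A(\zeta)+\delta)\delta_0\big\rangle .
\]
This is the logarithm of the Fuglede--Kadison determinant. The following fact is known, cf.\ \cite{Bro86}; we include a proof.

\begin{lem}\label{Sub}
The function $\mathcal D$ is subharmonic or identically $-\infty$.
\end{lem}
\begin{proof}
Let $\mathsf A_\Lambda$ be the restriction to a cube $\Lambda$. By the Cauchy--Binet formula, $\det(\mathsf A_\Lambda^*\mathsf A_\Lambda+\delta)$ is a sum of squared moduli of holomorphic functions. Its logarithm is therefore subharmonic. Take expectations, divide by $2|\Lambda|$, and let $\Lambda$ grow. Polynomial approximation of $\log(\cdot+\delta)$ shows that the result converges locally uniformly to the expression defining $\mathcal D$ at fixed $\delta$. The limit in $\delta$ is decreasing.
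\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\mathcal P$ be the set of real $\lambda$ with $N_\lambda(\{\mcL_\lambda=-\infty\})>0$. By Theorem \ref{Criterion}, localization holds on $\R$ for $\lambda\notin\mathcal P\cup\{0\}$.

Take an independent copy $V'$ of $V$, and apply Lemma \ref{Sub} to
\[
\mathsf A(\lambda)=(T+\lambda V)\otimes1-1\otimes(T+\lambda V'),\qquad\lambda\in\C .
\]
For real $\lambda$, the averaged spectral measure of $\delta_0\otimes\delta_0$ is the law of $E-E'$, where $E$ and $E'$ are independent with law $N_\lambda$. Hence
\[
\mathcal D(\lambda)=\iint\log|E-E'|\,dN_\lambda(E)\,dN_\lambda(E')=\int\mcL_\lambda\,dN_\lambda .
\]
In particular, $\mathcal P\subset\{\mathcal D=-\infty\}$. On the other hand,
\[
\mathcal D(0)=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}\log|F(e^{i\theta})-F(e^{i\theta'})|\,d\theta\,d\theta'>-\infty,
\]
because the logarithm of the modulus of a nonzero real-analytic function is locally integrable. Thus $\mathcal P$ has capacity zero.

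For (1) and (2), fix $\lambda$ and $E$. Let $T_w$ have kernel $t(x-y)w^{x-y}$, and apply Lemma \ref{Sub} to $T_w+\lambda V-E$ on the annulus $e^{-c_0}<|w|<e^{c_0}$. Conjugation by $e^{i\theta x}$ shows that $\mathcal D(w)$ depends only on $|w|$. Also $\mathcal D(1)=\mcL_\lambda(E)$. So if $\mcL_\lambda(E)=-\infty$, then $\mathcal D=-\infty$ on the unit circle, and hence everywhere. This is impossible if some circle $|w|=r$ in the annulus satisfies
\begin{equation}\label{circle}
\min_{|w|=r}|F(w)-E|>|\lambda|\,\|V_0\|_{L^\infty},
\end{equation}
since $T_r+\lambda V-E$ then has a uniformly bounded inverse.

The function $F$ is not constant, so for each $E$ there is such a circle on which $F\ne E$. By compactness, there is $\lambda_0>0$ such that \eqref{circle} can be arranged for all $|\lambda|<\lambda_0$ and all $|E|\le\|T\|+1$. After decreasing $\lambda_0$, the unit circle works for all other $E$. This proves (1).

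In case (2), $c_0$ may be taken arbitrarily large. The function $\sum_{n\ge0}t(n)w^n$ is entire, non-constant, and of order at most $1/b<\frac12$. Wiman's theorem states that the minimum modulus of such a function on the circles $|w|=r$ is unbounded as $r\to\infty$. The remaining part of $F$ is bounded on $|w|\ge1$. So \eqref{circle} can be arranged for all $\lambda$ and $E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Rational}]
Write $F=P/Q$ with coprime polynomials $P$ and $Q$, and let $\mathsf S\delta_y=\delta_{y+1}$. Apply Lemma \ref{Sub} to
\[
\mathsf A(w)=P(w\mathsf S)+Q(w\mathsf S)(\lambda V-E),\qquad w\in\C .
\]
Again $\mathcal D$ is radial, so $\mathcal D(1)\ge\mathcal D(0)$. Since $\mathsf A(1)=Q(\mathsf S)(H-E)$, operator monotonicity of the logarithm gives
\[
\mcL_\lambda(E)+\log\|Q(\mathsf S)\|\ge\mathcal D(1)\ge\mathcal D(0)=\E\log|P(0)+Q(0)(\lambda V_0-E)| .
\]
As $P(0)$ and $Q(0)$ are not both zero, the right side is finite except for at most two values of $E$. A finite set carries no continuous spectrum, so Theorem \ref{Criterion} completes the proof.
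\end{proof}

\appendix
\section{Opening a gap by Floquet--Bloch theory}\label{Floquet}
We prove Lemma \ref{Gap}. If $W$ has period $q$, then $T+W$ is the direct integral of the Hermitian matrices
\[
\mathsf h(\theta)_{xy}=\sum_nt(x-y+nq)e^{-in\theta}+W_x\delta_{xy},\qquad0\le x,y<q .
\]
They are $2\pi$-periodic and holomorphic in a strip around $\R$. By Rellich's theorem, $\mathsf h=\sum_je_j\Pi_j$, with distinct real-analytic functions $e_j$ on $\R$ and real-analytic spectral projections $\Pi_j$. Translation by $2\pi$ permutes the pairs $(e_j,\Pi_j)$, so each pair is periodic.

A {\it crossing} at $E$ is a pair $(j,\theta)$ with $e_j(\theta)=E$, taken modulo this translation. Call $E$ {\it generic} for $(W,q)$ if the following three conditions hold.
\begin{enumerate}
\item $E$ is not a critical value of any $e_j$. There are then finitely many crossings, at points $\theta_1,\dots,\theta_l$. They depend analytically on $E$, with derivatives $\theta_\alpha'\ne0$.
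\item At a crossing $(j,\theta)$, the entry $\Pi_j(\theta)_{xx}$ vanishes only if $\Pi_j(\cdot)_{xx}\equiv0$.
\item If $n_\alpha\in\Z$ and $\sum n_\alpha\theta_\alpha\in2\pi\Z$, then $\sum n_\alpha\theta'_\alpha=0$.
\end{enumerate}
Each condition excludes countably many energies. For (3), note that the energies violating it for given integers $n_\alpha$ are isolated. There are countably many pairs $(W,q)$ with values in $\{v_0,v_1\}$, so we may assume that $E$ is generic for all of them.

Choose $(W,q)$ to minimize the number $Z$ of real zeros of $\det(\mathsf h(\theta)-E)$, counted modulo $2\pi$ and with multiplicity. If $Z=0$, then $E\notin\sigma(T+W)$, and we are done. Suppose that $Z>0$.

Some $e_j$ then takes the value $E$. Being periodic, it does so with slopes of both signs. Choose $x$ with $\Pi_j(\cdot)_{xx}\not\equiv0$. The function $g(\theta)=(\mathsf h(\theta)-E)^{-1}_{xx}$ can be written as
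\[
g(\theta)=\sum_{\alpha=1}^l\varrho_\alpha\cot\frac{\theta-\theta_\alpha}2+g_0(\theta).
\]
Here $g_0$ is periodic, holomorphic near $\R$, and real on $\R$. Each $\varrho_\alpha$ is a non-negative multiple of $\theta_\alpha'$. By (2), both signs occur among the $\varrho_\alpha$, so
\begin{equation}\label{signs}
\sum|\varrho_\alpha|>\Big|\sum\varrho_\alpha\Big| .
\end{equation}

Now regard $W$ as $nq$-periodic. Its Bloch matrix at $\phi$ is unitarily equivalent to $\bigoplus_{n\theta\equiv\phi}\mathsf h(\theta)$. The determinant still has $Z$ real zeros, located at the points $n\theta_\alpha$. The diagonal entry of the resolvent at $x$ becomes
\[
g_n(\phi)=\frac1n\sum_{n\theta\equiv\phi}g(\theta)=\sum_\alpha\varrho_\alpha\cot\frac{\phi-n\theta_\alpha}2+\bar g_0+o(1),\qquad n\to\infty .
\]
Here $\bar g_0$ is the mean of $g_0$, and the error tends to zero locally uniformly in $\phi\in\C$.

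Exchange $v_0$ and $v_1$ on $x+nq\Z$. This adds $d=v_0+v_1-2W_x$ to one diagonal entry of the Bloch matrix, and so multiplies the determinant by $1+dg_n$. By the minimality of $Z$, the function
\[
(d^{-1}+g_n(\phi))\prod_\alpha(e^{i\phi}-e^{in\theta_\alpha})
\]
has at least $l$ real zeros modulo $2\pi$.

By (3) and Kronecker's theorem, for every $\xi\in\R$ the point $(\xi\theta'_\alpha)_\alpha$ is a limit of $(n\theta_\alpha)_\alpha$ modulo $2\pi$ along some sequence $n\to\infty$. Put $c=d^{-1}+\bar g_0\in\R$ and
\[
\Phi(\xi,\phi)=c+\sum_\alpha\varrho_\alpha\cot\frac{\phi-\xi\theta_\alpha'}2 .
\]
The product $\Phi(\xi,\phi)\prod_\alpha(e^{i\phi}-e^{i\xi\theta'_\alpha})$ is a polynomial in $e^{i\phi}$ of degree at most $l$. Its coefficient of degree $l$ is $c+i\sum\varrho_\alpha$. By Hurwitz's theorem, it either vanishes identically or has $l$ zeros on the unit circle. In both cases, Jensen's formula gives
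\begin{equation}\label{Jensen}
\frac1{2\pi}\int_0^{2\pi}\log|\Phi(\xi,\phi)|\,d\phi\le\log\Big|c+i\sum\varrho_\alpha\Big|\qquad\text{for all }\xi\in\R .
\end{equation}

For real $\phi$, the function $\Phi(\cdot,\phi)$ maps the upper half-plane into itself, because $\varrho_\alpha\theta_\alpha'\ge0$. Such a function is outer, so $\log|\Phi(iy,\phi)|$ is the Poisson integral of its boundary values. Therefore \eqref{Jensen} also holds for $\xi=iy$ with $y>0$. As $y\to\infty$, we have $\Phi(iy,\phi)\to c+i\sum|\varrho_\alpha|$ uniformly in $\phi$. Hence $\sum|\varrho_\alpha|\le|\sum\varrho_\alpha|$, which contradicts \eqref{signs}. \qed

\end{document}
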